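# The Gibbs states of the three-dimensional Ising model with weakly coupled layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all Gibbs states of the nearest-neighbour Ising ferromagnet on $\mathbb Z^3$ when the coupling within the horizontal layers is large and the coupling between them is small and positive. The extremal states are the plus state, the minus state, and the Dobrushin states with one flat interface parallel to the layers. This is a three-dimensional counterpart of the Aizenman–Higuchi theorem. The main step is a Mermin–Wagner theorem for lattice translations, valid under arbitrary boundary conditions. Its proof attaches the interface to a random real-valued deformation of space, and then removes the integrality constraints one scale at a time.

## 1. Introduction

Write the sites of $\mathbb Z^3$ as $(x,y,i)$, and call $\mathbb Z^2\times\{i\}$ the $i$-th *layer*. The Ising model on a finite set $\Lambda$ with boundary condition $\eta$ is the distribution
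$$
\mu_\Lambda^\eta(\sigma)\propto\exp\Big(\beta\sum_{\substack{u\sim v\\ \text{same layer}}}\sigma_u\sigma_v+\varepsilon\sum_{\substack{u\sim v\\ \text{adjacent layers}}}\sigma_u\sigma_v\Big) \tag{1.1}
$$
on the configurations $\sigma\in\{\pm1\}^{\mathbb Z^3}$ that agree with $\eta$ off $\Lambda$. A *Gibbs state* is a measure with these conditional distributions. Every Gibbs state is a mixture of extremal ones, two of which are the pure phases $\mu^+$ and $\mu^-$.

The *Dobrushin boundary condition at height $k$* is plus on the layers $i\ge k$ and minus below. We write $\mu_k^{\pm}$ for the limit of (1.1) under this condition, along boxes symmetric about the plane $i=k-\frac12$, and $\mu_k^\mp$ for its image under the spin flip.

In two dimensions, Aizenman [1] and Higuchi [14] proved that $\mu^+$ and $\mu^-$ are the only extremal states. Dobrushin [8] and van Beijeren [3] had shown that this is false in three dimensions, where flat interfaces are rigid at low temperature. The flat interface states are conjectured to be the only additional extremal states on $\mathbb Z^3$; see [9, 6].

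What is known concerns states with prescribed symmetries, or particular boundary conditions. Bodineau [4] and Raoufi [21] classified the translation-invariant states. Chen, Gheissari and Lubetzky [5] showed that a hard floor fails to hold an interface and repels it to logarithmic height. Laslier and Lubetzky [19] proved that low-temperature interfaces on a torus, with two positive slopes, scale to the Gaussian free field. Jiang and Lang [15] proved rigidity up to the critical point in dimensions $d\ge4$.

Behind these works lies the question of which interfaces can be held in place by any boundary condition at all. We answer it when the layers are weakly coupled.

### 1.1. Main result

**Theorem 1.1.** *There is $\beta_0$ such that for every $\beta\ge\beta_0$ there is $\varepsilon_0(\beta)>0$ with the following property. If $0<\varepsilon\le\varepsilon_0(\beta)$, then the extremal Gibbs states of (1.1) are exactly*
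$$
\mu^+,\qquad \mu^-,\qquad \mu_k^{\pm}\ \text{ and }\ \mu_k^{\mp}\quad(k\in\mathbb Z).
$$
*In particular, every Gibbs state is invariant under all translations parallel to the layers.*

Thus no Gibbs state has a vertical or tilted interface, a step, an edge, a corner, a saddle, or several interfaces. To our knowledge, this is the first description of all Gibbs states of a three-dimensional nearest-neighbour Ising ferromagnet in its coexistence region.

**Remark 1.2.** Neither restriction on $\varepsilon$ can be dropped. At $\varepsilon=0$ there are uncountably many extremal states. If $\sinh2\beta\,\sinh2\varepsilon>1$, then van Beijeren's inequality gives rigid vertical interfaces. So for a fixed small ratio $\varepsilon/\beta$, vertical interfaces undergo a roughening transition inside the ordered phase: they are rigid for very large $\beta$ and delocalized at $\beta=\beta_0$.

**Remark 1.3.** The isotropic case $\varepsilon=\beta$ remains open. It has rigid interfaces normal to all three axes, so the translation invariance on which our proof rests fails there.

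### 1.2. Further prior work and proof ideas

Most of the paper is devoted to the following statement.

**Theorem 1.4.** *Under the assumptions of Theorem 1.1, every extremal Gibbs state is invariant under the translations $(2\mathbb Z)^2\times\{0\}$.*

Distinct extremal states are mutually singular. It therefore suffices to shift the interface near the origin at a cost that is bounded uniformly in the volume. This is the approach of Fröhlich and Pfister [11] and Richthammer [22] to continuous translations in the plane.

For a lattice translation, the obvious maps, such as the lifting maps of [5], create a step whose cost is proportional to the perimeter. Avoiding this cost is a problem of Kosterlitz–Thouless type. Fröhlich and Spencer [12] solved it for certain height functions by a multiscale Fourier expansion, and Sheffield [23] and Lammers [18] gave arguments based on planarity. Our interface has unknown topology, is not a graph over a plane, and obeys hard-core constraints. We proceed as follows.

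1. *The interface* (Section 2). As in [8, 5], we sum out the bubbles by a cluster expansion. What remains has quadratic area growth under every boundary condition.
2. *Switches* (Section 3). A long contour has many steps whose reversal translates the rest of the contour by two units. This is a pattern argument in the spirit of Kesten [16], and it uses an estimate of Coquille and Velenik [7].
3. *A deformable grid* (Section 4). We attach the contours to a random Lipschitz deformation of space. Given suitable data, the interface only tilts the law of the deformation by a linear term and imposes linear and integrality constraints on it.
4. *Removing integrality* (Section 5). We sum over one collective coordinate at a time. Each summation either erases an integrality constraint or, with small probability, passes it to the next scale. The strategy is modelled on [12], but it works with conditional probabilities in real space. The bookkeeping of sparse defects follows Gács [13].
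5. *Periodic states* (Section 6). These are classified by the reflection method of van Beijeren [3] and Messager and Miracle-Solé [20], together with cluster swapping as in [23].

**Notation.** The letter $K$ denotes absolute constants, and $C,c>0$ denote constants depending only on $\beta$. They may change from line to line. Distances are in the $\ell^\infty$ norm. We fix $\beta$ large, then $\delta>0$ small, and then take $\varepsilon$ small. Put
$$
R=\lfloor\delta/\varepsilon\rfloor,\qquad \ell=\lfloor R^{1/100}\rfloor,\qquad s=\delta^{-3/4}.
$$
In Sections 2–4, $o(1)$ refers to $\varepsilon\to0$ with $\beta$ and $\delta$ fixed. For $z\in\mathbb R^3$, let $Q(z,r)$ be the box with centre $(Rz_1,Rz_2,z_3)$ and half-sides $rR,rR,r$. *Rescaled* distances are measured in these units. A *cell* is a box of the grid of $R\times R\times1$ boxes.

## 2. The interface and its growth

This section defines the interface, states its cluster expansion, and bounds its area.

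### 2.1. Contours, bubbles and the interface

Let $\Lambda$ be a box. We may assume that $\eta=+$ at distance greater than $1$ from $\Lambda$. In each layer, the usual fixed rounding of corners splits the dual edges between opposite spins into closed *contours*, made of $x$-steps and $y$-steps. Deleting a contour, by flipping the spins it encloses, leaves the other contours unchanged.

A contour is *inner* if it encloses only sites of $\Lambda$. It is *short* if it is inner and has length at most $R$, and *long* otherwise. Let $\xi$ be the configuration obtained from $\sigma$ by deleting all short contours. We identify a configuration with its family of contours.

A *ceiling bond* of a family $\mathcal C$ is a vertical bond whose ends have opposite spins in the configuration $\mathcal C$. Write $\operatorname{area}(\mathcal C)$ for the number of ceiling bonds and $\operatorname{len}(\mathcal C)$ for the total length.

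A *tube* is a line $\mathbb R\times\{y\}\times\{i+\frac12\}$ with $y,i\in\mathbb Z$. Each $y$-step across row $y$ in layer $i$ or $i+1$ projects to a point of this tube, called a *crossing*. The *trace* of $\mathcal C$ on a tube is the union of its crossings and the closed unit segments centred at its ceiling bonds.

**Definition 2.1.** The *surface* of $\xi$ is the union of its contours and traces, with each crossing glued to its step. A *bubble* is a connected component of the surface all of whose contours are inner. The *interface* $\zeta$ is obtained from $\xi$ by deleting all bubbles.

Each connected piece of a trace contains an even number of crossings. Hence the traces of the components, each computed as a family on its own, partition the trace of $\xi$. A bubble of length $t$ has horizontal diameter at most $Kt$, because its ceilings are enclosed by its contours. It meets at most $t/R$ layers.

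We also need a robust version of a bubble. Let $\mathcal C$ be a family of long inner contours.

- $\mathcal C$ is *linked* if its contours can be joined into a tree by tube segments between crossings, of total length at most $\operatorname{area}(\mathcal C)+\sqrt R\operatorname{len}(\mathcal C)$.
- $\mathcal C$ is *removable* if its contours occur in $\sigma$, and all but $\sqrt R\operatorname{len}(\mathcal C)$ of its ceiling bonds are ceiling bonds of $\xi$.

A bubble is linked, and any union of bubbles of $\sigma$ is removable. The next proposition is proved in Appendix A.

**Proposition 2.2.** *The following hold uniformly in $\Lambda$ and $\eta$.*

*(a) The probability of an interface $\zeta$ is proportional to*
$$
\exp\Big(-2\beta\operatorname{len}(\zeta)-\sum_{\Delta:\,\Delta\cap\zeta\ne\emptyset}\varphi(\Delta)+\sum_v\sum_{d\ge1}h_{v,d}(\zeta)\Big).\tag{2.1}
$$
*Here $\Delta$ ranges over sets of dual edges of one layer with diameter at most $\ell^{1/5}$, and $\sum_{\Delta\ni e}|\varphi(\Delta)|e^{c\operatorname{diam}\Delta}\le C$ for every edge $e$. The function $h_{v,d}$ is defined on all spin configurations, depends on the spins within distance $d$ of $v$, and satisfies $|h_{v,d}|\le C\varepsilon e^{-cd}$. Both $\varphi$ and $h$ are translation covariant as long as their range lies in $\Lambda$.*

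*(b) For every local function $f$ and $\alpha>0$ there is a local function $f_\alpha$ such that $|\mathbb E[f(\sigma)\mid\zeta]-f_\alpha(\zeta)|\le\alpha$ whenever $\Lambda$ contains the support of $f_\alpha$. The map $f\mapsto f_\alpha$ commutes with translations.*

*(c) For every family $\mathcal C$ of long inner contours and every dual edge $e$,*
$$
\mathbb P(\mathcal C\text{ is removable})\le e^{-(2\beta-2)\operatorname{len}(\mathcal C)-\frac32\varepsilon\operatorname{area}(\mathcal C)},\qquad 
\sum_{\mathcal C\ni e\text{ linked}}e^{-\beta\operatorname{len}(\mathcal C)-\varepsilon\operatorname{area}(\mathcal C)}\le e^{-R}.
$$

### 2.2. Quadratic growth

**Lemma 2.3.** *Let $r\ge2$, and condition on arbitrary spins outside $Q(z,2r)\subset\Lambda$.*

*(a) The expected number of steps in $Q(z,r)$ that belong to contours of length at least $\sqrt R$ is at most $Cr^3R$.*

*(b) Consider the connected pieces of the surface inside $Q(z,r)$ with rescaled diameter at least $r/1000$. The expected number of cells that they meet is at most $Cr^2/\delta$.*

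*Proof.* We begin with (b). The law of the spins in $Q(z,2r)$ has density at most $\exp(Kr^2(\beta R+\varepsilon R^2))\le e^{Cr^2R}$ with respect to the plus boundary condition. Making the outside spins plus does not change the surface inside $Q(z,r)$. Each piece under consideration then lies in a bubble of length at least $rR/K$.

Let $S$ be the sum of $\operatorname{len}+\frac\varepsilon2\operatorname{area}$ over such bubbles. By Proposition 2.2(c), under the plus boundary condition,
$$
\mathbb E^+e^S\le\exp\Big(\sum_{\mathcal C\text{ linked},\ \operatorname{len}(\mathcal C)\ge rR/K}e^{-(2\beta-3)\operatorname{len}(\mathcal C)-\varepsilon\operatorname{area}(\mathcal C)}\Big)\le e.
$$
Jensen's inequality gives $\mathbb ES\le Cr^2R$. A cell met by a bubble is either adjacent to one of its contours or covered by its ceilings. So the number of cells is at most $K(S/R+S/(\varepsilon R^2))$, which proves (b).

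For (a), use the same argument in one layer. The law in a square of side $3R$ has density at most $e^{CR}$ with respect to the planar model with plus boundary condition. Under the latter, the Peierls bound shows that the total length $S$ of contours of length at least $\sqrt R$ satisfies $\mathbb E^+e^S\le e$. Sum over cells. ∎

## 3. Switches

We show here that long contours can be stretched in the $x$-direction in many ways.

For an $x$-step $j$ of an oriented contour, let $\gamma_j$ be the path consisting of $j$ and the two *halves* of $\ell$ steps before and after it. *Reversing* $j$ replaces it by the opposite step. This translates the second half by $\pm2e_1$ and gives a path $\gamma_j'$. Put
$$
\psi(\gamma)=\exp\Big(-\sum_{\Delta\cap\gamma\neq\emptyset}\varphi(\Delta)\Big).
$$
Set $\pi_j=\min\{1,\psi(\gamma_j')/\psi(\gamma_j)\}$ if the two halves are vertex-disjoint in both $\gamma_j$ and $\gamma'_j$, and $\pi_j=0$ otherwise. Then
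$$
\psi(\gamma_j)\pi_j\quad\text{is unchanged when $j$ is reversed.}\tag{3.1}
$$

An *arc* is an oriented stretch of a long contour with between $R$ and $2R$ steps. Let $N_+$ and $N_-$ be the sums of $\pi_j$ over its right and left steps, respectively, counting only those $j$ for which $\gamma_j$ lies in the arc.

**Lemma 3.1.** *There is $c_0=c_0(\beta,\delta)>0$ such that, given arbitrary spins outside $Q(z,50)\subset\Lambda$, the following hold inside $Q(z,20)$ with probability at least $1-C\delta$.*

- *(G1) Any two steps of long contours, in the same layer and at distance at most $\ell^{1/4}$, lie within $K\ell^{2/3}$ steps of each other along one contour.*
- *(G2) Every arc has $N_\pm\ge c_0R$.*
- *(G3) The long contours have total length at most $R/\delta$.*

*Proof.* Property (G3) follows from Lemma 2.3(a) and Markov's inequality.

**Separation.** We use the following result [7, Lemma 3.2]. Consider the planar Ising model below its critical temperature, in a large square of radius $t$, with any boundary condition. For $a\in(\frac34,1)$, the probability that two open contours meet the concentric square of radius $t^a$ is at most $\exp(-ct^{2a-1})$. Here an open contour is a piece of a contour with both ends on the boundary of the square.

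Let $S_t(p)$ be the square of radius $t$ around $p$ in a layer. Call it *crowded* if two of its open contours meet $S_{t^{3/4}}(p)$. For $t\le\ell^{14}$, the neighbouring layers change probabilities in $S_t(p)$ by a factor at most $2$. Taking $a=4/5$ gives
$$
\mathbb P(S_t(p)\text{ is crowded}\mid\text{spins outside }S_t(p))\le e^{-\sqrt t},\qquad C\le t\le\ell^{14}.\tag{3.2}
$$
Also, a given short contour $\gamma$ occurs with probability at most $e^{-2\beta|\gamma|+4\varepsilon|\gamma|^2}\le e^{-\beta|\gamma|}$.

So with probability $1-o(1)$, no square in $Q(z,21)$ with $\ell^{1/3}\le t\le\ell^{14}$ is crowded, and no contour there has length in $(\ell^2,R]$. This gives (G1).

**Regular vertices.** Let $b$ be a large constant. Call a dual vertex $p$ *regular* if it lies on a contour longer than $\ell^3$, and no square $S_t(p')$ with $b/3\le t\le2\ell$ and $|p'-p|\le3t$ is crowded.

Suppose that a long contour passes within $3t$ of $p'$. The square $S_t(p')$ cuts it into at most $Kt$ pieces. Hence some stretch of a contour with $\sqrt R$ steps avoids $S_{t+2}(p')$ and comes within $4t$ of $p'$. This last event is determined outside $S_t(p')$. By Lemma 2.3(a), the expected number of $p'$ for which it holds is at most $Ct^2R$.

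By (3.2), the expected number of irregular vertices on long contours in $Q(z,20)$ is therefore at most $CR\sum_{t\ge b/3}t^4e^{-\sqrt t}$. Fix $b=b(\beta,\delta)$ so that there are at most $R/10$ of them with probability $1-\delta$. Every arc then has at least $R/3$ regular vertices.

**A local modification.** Let $p$ be regular. Let $p_1,p_2$ lie on its contour on opposite sides of $p$, within $2\ell$ steps, and suppose $r=|p_1-p|\ge b$. They cannot lie on the same open contour of $S_{\lfloor r/2\rfloor}(p_1)$, since the contour would then have length at most $K\ell^2$. Hence
$$
|p_1-p_2|>(r/3)^{3/4}.\tag{3.3}
$$

The square $S_{b^2}(p)$ is not crowded. So apart from the open contour through $p$, every contour meeting $S_b(p)$ is closed inside $S_{b^2}(p)$. Delete these closed contours, and delete the part of the open contour between its first and last visits to $S_b(p)$.

Rejoin the two ends by a simple path in $S_b(p)$. Choose it to contain an $x$-step $j$ at $p$, of prescribed direction, with three upward steps on either side. By (3.3), each end is far from the opposite half of the contour. We can therefore choose the path so that the two halves stay at distance greater than $2$, except next to $j$.

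The halves are then disjoint before and after reversing $j$. By (3.3), the sets $\Delta$ meeting both halves have total weight at most $C(b)$, so $\pi_j\ge c_1=c_1(\beta,b)$. The modification changes spins only in $S_{b^2}(p)$.

**Counting.** Orient the contours with plus on their left, and fix one of the two directions of an $x$-step. For a square $P$, let $X_P$ be its number of regular vertices. Let $Y_P$ be its number of steps in this direction that have $\pi_j\ge c_1$ and lie on contours longer than $\ell^2$.

Let $P$ have side $\ell^3$. Both counts are at most $2\ell^6$ and are determined within distance $2\ell^3$ of $P$. Given the spins outside that neighbourhood, the modification shows $\mathbb EY_P\ge c_2\mathbb EX_P$ for some $c_2=c_2(\beta,b)\in(0,1)$. The inequality $e^a\le1+a+a^2$ for $|a|\le1$ then gives
$$
\mathbb E\exp\Big(\frac{c_2X_P/2-Y_P}{6\ell^6}\Big)\le1.
$$
Split the squares $P$ into boundedly many classes with disjoint neighbourhoods, and apply Markov's inequality in each class. With probability $1-o(1)$, every square $P'$ of a grid of mesh $\ell^{10}$ in $Q(z,21)$ satisfies $Y_{P'}\ge c_2X_{P'}/2-\ell^7$.

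An arc meets at most $KR/\ell^{10}$ of these squares, so they contain at least $c_2R/7$ counted steps. Those steps lie on long contours. As no square of radius $\ell^{14}$ is crowded, they lie within $K\ell^{28}$ steps of the arc along its own contour. This proves (G2). ∎

## 4. A deformable grid

From now on $\Lambda=Q(0,10n)$, the boundary condition is arbitrary, and $n$ is large. We attach the interface to an independent random grid. We then compute the conditional law of the grid given the shape of the interface relative to it.

### 4.1. The grid

A *node* is a pair $v=(z,h)$, where the *height* $h\le2n$ is a power of two and $z\in h\mathbb Z^3$. We identify $z$ with $(z,1)$.

For a function $G$ on nodes, let $\bar G_v$ be the multilinear interpolation at $z$ of its values at height $2h$, with $\bar G_v=0$ at the top height. The nodes used in this interpolation are the *parents* of $v$. Put $DG=G-\bar G$. A *tent* of radius $r$ is a set
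$$
B(z,r)=\{(z',h):|z'-z|\le r,\ h\le r\}.
$$

Let $(u_v)$ be independent of each other and of $\sigma$, with density $w(u)\propto(1-u^2/s^2)_+^{10}$. Define $X$ by $DX=u$, and let $W$ be the restriction of $X$ to height $1$. The noise at height $h$ contributes to $W$ a function that is bounded by $s$ and changes by at most $2s/h$ between neighbours. Hence
$$
|W_z-W_{z'}|\le4s\,|z-z'|_1.\tag{4.1}
$$
The *wall* of $z$ is the number $Rz_1+W_z$, and we write $\hat z=z+(W_z/R)e_1$.

### 4.2. The skeleton

Given $\sigma$ and $X$, make the following independent choices.

*Marks.* Give each contour of $\zeta$ a uniform starting step and orientation. Cut it into arcs, all of length $R$ except the last. The ends of the arcs are called *marks*. A contour of $\zeta$ shorter than $R$ touches the boundary and will never move.

*Labels.* A mark at $(x,y,i)$ receives a label $z=(z_1,\lfloor y/R\rfloor,i)$. Here $z_1$ is one of the two integers whose walls bracket $x$, chosen with the linear interpolation weights. Let $V$ be the set of labels.

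*Lists.* For each arc, choose $a$ uniformly in $\{0,\dots,2\ell\}$. Draw an ordered list of $a$ right steps followed by $2\ell-a$ left steps, independently, with probabilities $\pi_j/N_\pm$. Replace the list by the empty list if $N_+N_-=0$, or if two entries are within $3\ell$ steps of each other.

**Definition 4.1.** The *skeleton* consists of the following data:

- for each contour, its sequence of arcs;
- for each arc, its list and its sequence of steps, with the directions of the listed steps erased;
- for each mark $(x,y,i)$ with label $z$, the values $z$, $y$, $x-W_z$ and $x\bmod2$;
- the values of $X$ outside $B(0,n)$.

The skeleton confines $X$ to a coset of the group of functions that vanish outside $B(0,n)$ and take even integer values on $V$. Call $X'$ in this coset *admissible* if $|DX'|<s$ everywhere.

An admissible $X'$ determines a family of closed paths as follows. Move each mark with label $z$ by $W'_z-W_z$ in the $x$-direction. In each arc, direct the first $a'$ listed steps to the right and the others to the left, with $a'$ chosen to match the two end marks. If this is impossible, use the best $a'$ and close the gap with extra $x$-steps. By (4.1),
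$$
\text{each step of an arc starting at label $z$ moves by }W'_z-W_z+O(s).\tag{4.2}
$$

These paths define a spin configuration $\zeta'$ by parity. To find a spin of $\zeta'$, count the crossings of the ray to its left. The contribution of a distant arc is fixed by the skeleton. So $\zeta'$ near the wall of $z$ depends only on $W'$ near $z$, and it is translated when an even integer is added to $W'$ there.

### 4.3. Factorization and defects

Given the skeleton, $X$ has density proportional to $F(X')\prod_vw(DX'_v)$ with respect to Haar measure on its coset. Here $F(X')$ is the weight (2.1) of $\zeta'$, multiplied by the probability of making the recorded choices. It is zero if the paths do not form a valid interface with this skeleton.

The length of the interface is constant wherever $F>0$. Up to a constant, $F$ is therefore the product of the following factors.

**(a) Arcs.** Order the arcs in a way determined by the skeleton. The factor of an arc is the probability of its list, multiplied by $\exp(-\sum\varphi(\Delta))$, where the sum is over the sets that meet this arc and no earlier one. The factor is zero if a gap has to be closed.

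**(b) Marks.** The factor of a mark is the probability of its label.

**(c) Compatibility.** For $z\in V$, take the indicator that the arcs starting at label $z$ are compatible with themselves and with all other arcs.

**(d) Absence of bubbles.** For $z\in V$ and $m\ge0$, take the indicator that there is no bubble whose set of labels has diameter $m$ and lexicographically first element $z$.

**(e) Weak interactions.** For each $z$ and $d$, take $\exp H_{z,d}$, where
$$
H_{z,d}=\sum_{y:\lfloor y/R\rfloor=z_2}\int_{Rz_1+W'_z}^{R(z_1+1)+W'_{z+e_1}}h_{(\lfloor x\rfloor,y,z_3),d}(\zeta')\,dx.
$$

If $V\cap B(z,d+10)=\emptyset$, the integrand in (e) does not depend on $x$ or on $X'$. Then $H_{z,d}$ is affine in $X'$. We set these factors aside, discard all constant factors, and combine the terms with $d\ge n$ into one factor of radius $20n$.

Each remaining factor $F_i$ depends only on a tent that meets $V$. It is unchanged when an even integer is added to $X'$ on that tent. The radius of the tent is $K$ for (a)–(c), $m+K$ for (d), and $d+K$ for (e).

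For each factor we choose a minorant $\underline F_i\le F_i$ on the admissible set, as a function of the skeleton. In cases (b)–(e), take the infimum of $F_i$. In case (a), let $z,z'$ be the labels at the ends of the arc. Take the exponential of an affine function of $W'_z-W'_{z'}$ that maximizes $\inf\underline F_i/F_i$, or zero if there is no such minorant.

Declare the tent of $F_i$ to be a *defect* with probability $1-\underline F_i(X)/F_i(X)$, independently for each $i$. Let $\mathbb G_0$ be the group of functions that vanish outside $B(0,n)$, are even on $V$, and are constant on each defect. Let $\mathcal D_0$ be the $\sigma$-field generated by the skeleton, the set of defective factors, and $X$ modulo $\mathbb G_0$.

**Proposition 4.2.** *(i) Given $\mathcal D_0$, the vector $X$ has a density on its coset of $\mathbb G_0$ that is proportional to*
$$
\exp(\text{an affine function of }X)\prod_vw(DX_v).\tag{4.3}
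$$

*(ii) There are independent random vectors $(U_z)$, independent of $(\sigma,u)$, and events $\mathsf D(z,m)$ with the following properties. If $B(z,m)$ is a defect, then $\mathsf D(z,m)$ occurs. The event $\mathsf D(z,m)$ is determined by $U$ and $W$ within distance $Km$ of $z$, and by the spins in $Q(\hat z,Km)$. Finally,*
$$
\mathbb P\big(\mathsf D(z,m)\mid u,\ \text{spins outside }Q(\hat z,Km)\big)\le C\delta^{1/4}e^{-\sqrt m}.\tag{4.4}
$$

*Proof.* A factor that is not defective contributes $\underline F_i$ to the conditional density, and this is the exponential of an affine function. A defective factor contributes $F_i-\underline F_i$, which is constant on cosets of $\mathbb G_0$. This proves (i). For (ii) we treat the factors in turn.

**Factors (a)–(c).** Suppose that (G1)–(G3) hold around $\hat z$, so that at most $K/\delta$ arcs are nearby. Each has, with probability $1-o(1)$, a nonempty list with $Ks\le a\le2\ell-Ks$. Assume this too. Then no nearby gap has to be closed for any admissible $X'$.

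By (4.2), steps at distance greater than $\ell^{1/4}$ remain at distance greater than $\ell^{1/4}/2$. By (G1), closer steps have at most one listed step $j$ between them, and reversing it causes no collision because $\pi_j>0$. So factor (c) equals $1$ for all admissible $X'$.

For the same reason, a set $\Delta$ meets the contours only within one stretch of $K\ell^{2/3}$ steps. Reversing a listed step $j$ therefore multiplies the exponential in (a) by exactly $\psi(\gamma_j')/\psi(\gamma_j)$. The probability of the list is
$$
\frac1{2\ell+1}\,N_+^{-a'}N_-^{-(2\ell-a')}\prod_{j\text{ listed}}\pi_j .
$$
By (3.1), the change in $\prod\pi_j$ cancels the change in the exponential.

At most $Ks$ steps of the arc are reversed, so $N_\pm$ change by $O(s\ell)$. By (G2), the logarithm of factor (a) is affine in $a'$ up to an error $O(s\ell^2/(c_0R))=o(1)$. Hence this factor is defective with probability $o(1)$.

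The label of a mark has weight at least $R^{-1/2}$, except with probability $2R^{-1/2}$. This weight changes by at most $Ks/R$ over the admissible set. So factor (b) is also defective with probability $o(1)$.

The auxiliary choices are conditionally independent, and only $K/\delta$ of them are made next to each wall. We can therefore realize them so that a failure there forces a uniform coordinate of the corresponding $U_z$ to be $o(1)$. Lemma 3.1 now gives (4.4) for these factors.

**Factors (d).** Such a factor can be defective only if some family $\mathcal C\subset\zeta$ becomes a bubble for an admissible $X'$. We claim that $\mathcal C$ is then linked and removable in $\sigma$.

Fix a tube. By (4.1) and (4.2), there is an increasing map $\Phi$ of the tube, with slope $1+o(1)$, that takes each crossing to within $O(s)$ of its new position. Let $p$ be a point at distance greater than $Ks$ from the crossings of $\mathcal C$. Then $p$ lies in the trace of $\mathcal C$ if and only if $\Phi(p)$ lies in the trace of the bubble.

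The trace of the bubble contains no crossing of any other contour. So if $p$ lies in the trace of $\mathcal C$, every crossing is on the same side of $p$ as its new position is of $\Phi(p)$. Hence $p$ lies in a ceiling of $\zeta$, and thus of $\xi$.

The excluded points have total length at most $Ks\operatorname{len}(\mathcal C)$. This proves that $\mathcal C$ is removable. A spanning tree of the bubble, made of segments between consecutive crossings, shows in the same way that $\mathcal C$ is linked.

If the labels of $\mathcal C$ have diameter $m$, then $m\le K(\operatorname{len}(\mathcal C)+\operatorname{area}(\mathcal C)/R)$. By Proposition 2.2(c), such a family exists near $\hat z$ with probability at most $KR^2e^{-R-\delta m/K}$. This is $o(1)e^{-\sqrt m}$, uniformly in $m$.

**Factors (e).** Let $\mathcal L$ be the length of the long contours in $Q(\hat z,d+K)$. By (4.2), after a common translation, the spins relevant to $H_{z,d}$ change only within distance $Ksd$ of these contours. The limits of integration move by $O(s)$. So the oscillation of $H_{z,d}$ is at most
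$$
C\varepsilon s\,d^4e^{-cd}(R+\mathcal L).
$$
A defect forces a uniform coordinate of $U_z$ to be below this number. By Lemma 2.3(a), this has probability at most $C\delta s\,d^7e^{-cd}$, and $\delta s=\delta^{1/4}$. The combined factor with $d\ge n$ has oscillation exponentially small in $n$. ∎

## 5. Removing the integrality constraints

Let $S$ denote the translation by $2e_1$. The goal of this section is the following estimate.

**Proposition 5.1.** *For every local function $f$ with $|f|\le1$,*
$$
\limsup_{n\to\infty}\ \sup_\eta\ |\mathbb Ef(\zeta)-\mathbb Ef(S\zeta)|\le\tfrac12 .
$$

*Proof of Theorem 1.4.* Let $\mu$ be extremal. The DLR equations and Propositions 2.2(b) and 5.1 give $|\mu(f)-\mu(f\circ S)|\le\frac12$ for all local $f$ with $|f|\le1$. So the extremal states $\mu$ and $S\mu$ are not singular, and they coincide. The translation by $2e_2$ follows by symmetry. ∎

We use absolute constants chosen in this order: a large power of two $L$, a small $\lambda>0$, the value $\theta=\lambda^2/5$, a large even integer $M$, and a small $\kappa>0$. The parameter $\delta$ is chosen after all of them. The scales are $r_k=L^{k+1}$.

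### 5.1. One coordinate

Let $q$ be a log-concave probability density on $\mathbb R$. Call $q$ *wide* if $\max q\le\theta$. Call a point $t$ *soft* if $(\log q)''\ge-M^{-3}$ on $[t-M,t+M]$. For a coset $\mathcal T$ of $2\mathbb Z$, put $\rho(\mathcal T)=\sum_{t\in\mathcal T}q(t)$, and let $q_{\mathcal T}=q/\rho(\mathcal T)$ be the resulting law on $\mathcal T$.

**Lemma 5.2.** *If $q$ is wide, then $|\rho(\mathcal T)-\frac12|\le\theta$ for every coset, and $q_{\mathcal T}$ is within total variation distance $3\theta$ of its translate by $2$. If $q$ is not wide, then the soft points have $q_{\mathcal T}$-probability at most $\theta$.*

*Proof.* Since $q$ is unimodal, $|2\rho(\mathcal T)-1|\le2\max q$ and $\sum_{t\in\mathcal T}|q(t+2)-q(t)|\le2\max q$. This proves the first assertion.

Let $t$ be soft, with $a=(\log q)'(t)\ge0$. If $a\le\theta/4$, then $(\log q)'\le\theta/3$ on the interval of length $M$ to the left of a mode. Then
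$$
1\ge\max q\int_0^Me^{-\theta x/3}dx\ge\max q/\theta,
$$
so $q$ is wide. If $a>\theta/4$, then $q(t+M)\ge e^{\theta M/4-1}q(t)$. Points of this second kind have total probability at most $\theta/2$. Negative slopes are symmetric. ∎

Put $T_v=s/(s-|u_v|)\ge1$. Then $\mathbb ET_v^8\le K$ and $-(\log w)''(u_v)\le20T_v^2/s^2$. Suppose that $q(t+x)\propto e^{ax}\prod_vw(u_v+xd_v)$ as a function of $x$. This density is log-concave, and for $\kappa$ small,
$$
\sum_vd_v^2T_v^2<\kappa s^2\quad\Longrightarrow\quad t\text{ is soft.}\tag{5.1}
$$

### 5.2. The elimination procedure

We reveal information in stages, without changing the law of the original sample. At each time we have a $\sigma$-field $\mathcal D$, a $\mathcal D$-measurable closed group $\mathbb G$, a random vector $Y$, and a list of tents, some of which are *live*. We maintain the following property.

> **(I)** Given $\mathcal D$, the vector $Y$ has a density of the form (4.3) on a coset of $\mathbb G$. The product runs over those $v$ for which $DY_v$ is not constant on the coset, and $DY_v=u_v$ for these $v$.

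Initially $Y=X$, and the tents are the defects, all of them live. Choose $k_*$ with $\sqrt n\le r_{k_*}<L\sqrt n$. Add the live *central tent* $B(0,r_{k_*})$ and regard it as one more defect. Starting from $\mathcal D_0$, reveal $X$ modulo the functions in $\mathbb G_0$ that are constant and even on this tent. Then (I) holds by Proposition 4.2.

**Stage 0.** We make a *move* $(0,z)$ at each $z\in V\cap B(0,n)$ outside the defects. Replace $Y_z$ by $\bar Y_z$, thereby forgetting $t=u_z$. Given the new vector, $t$ has law $q_{\mathcal T}$, where $q(t)\propto e^{at}w(t)$ is $\mathcal D$-measurable and $\mathcal T$ is determined by $\bar Y_z\bmod2$. The density of the new vector acquires the factor $\rho(\mathcal T)$.

Using fresh randomness, let the move *fail* with probability
$$
1-\frac{\min_{\mathcal T'}\rho(\mathcal T')}{\rho(\mathcal T)},\tag{5.2}
$$
and reveal the outcome. If the move does not fail, the factor becomes a constant. If it fails, add the live tent $B(z,2)$, and reveal $Y$ modulo the functions that are also constant and even on it. The factor is then constant on the new coset.

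From now on, $\mathbb G$ consists of the functions $G$ such that:

- $G$ vanishes outside $B(0,n)$, and $DG=0$ at the sites of the stage-0 moves;
- $G$ is constant on each tent;
- this constant is an even integer on each live tent.

Thus integrality remains only on the live tents.

**Stage $k\ge1$.** A point of $\mathbb Z^3$ is *live* if it lies in a live tent. An *island* is a nonempty set of live points, of diameter at most $r_k$, at distance greater than $1000r_k$ from all other live points.

For each island present at the start of the stage, choose $c\in r_k\mathbb Z^3$ within $r_k/2$ of one of its points. If $B=B(c,20r_k)$ lies in $B(0,n)$, we make the move $(k,c)$ described next. The moves of a stage are made in a fixed order.

Lemma 5.3 below supplies a function $g$ that equals $1$ on the tents of the island. Add $B$ to the list of tents, and let $\mathbb G'$ be the group obtained when neither $B$ nor the tents of the island are live. Reveal $Y$ modulo the subgroup
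$$
\{G+tg:\ G\in\mathbb G',\ G|_B+t\in2\mathbb Z\}\subset\mathbb G .
$$
Write $Y=Y'+tg$, where $t$ is the difference between $Y_c$ and the value of $Y$ at a fixed node of $B$ where $g=0$. Then $Y'$ ranges over a coset of $\mathbb G'$. The variable $t$ ranges over a coset $\mathcal T$ of $2\mathbb Z$ determined by $Y'_c\bmod2$.

The support of $Dg$ lies in $B$ together with its parents, so $DY'$ is known on this support. Consequently, given $Y'$, the variable $t$ has law $q_{\mathcal T}$, where
$$
q(t)\propto e^{at}\prod_{v:Dg_v\ne0}w(DY'_v+t\,Dg_v)
$$
is determined by the revealed information. The marginal density of $Y'$ is of the form (4.3) multiplied by $\rho(\mathcal T)$.

Replace $Y$ by $Y'$, and let the move fail with probability (5.2). If it fails, make $B$ live and reveal $Y'_c\bmod2$. In either case the tents of the island cease to be live, and (I) holds again.

Let $T_{j,y}$ be the maximum of $T_v$ over the boundedly many nodes of height $4r_j$ or $32r_j$ within distance $100r_j$ of $y$.

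**Lemma 5.3.** *For each move $(k,c)$ with $k\ge1$ there is a function $g$, determined by the earlier tents, with the following properties. It equals $1$ on $B(c,2r_k)$, is constant on every earlier tent, and vanishes on the live tents outside the island. We have $Dg=0$ at height $1$. The supports of $g$ and $Dg$, and the parents of the latter, lie in $B(c,14r_k)$. Moreover,*
$$
\sum_v(Dg_v)^2T_v^2\le K\Big(T_{k,c}^4+r_k^{-2}\sum_{(j,y)}r_j^6T_{j,y}^4\Big),\tag{5.3}
$$
*where the sum is over the moves $(j,y)$ with $1\le j<k$ and $2r_k\le|y-c|\le14r_k$.*

*Proof.* Set $g=1$ at the nodes of height $4r_k$ within $8r_k$ of $c$. Set $g=0$ at all other nodes of this or greater height, and interpolate downwards.

Now take $j=k-1,\dots,1$ in turn. For each move $(j,y)$, replace the values at the nodes of height $32r_j$ within $64r_j$ of $y$ by the current value $g_y$, and interpolate downwards again.

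Moves of the same stage $j$ are at least $990r_j$ apart, so these corrections do not interact. The correction at $(j,y)$ makes $g$ constant on $B(y,32r_j)$. The corrections of a stage $j'<j$ shrink any region of constancy by at most $200r_{j'}$. Hence the final $g$ is constant on $B(y,20r_j)$, equals $1$ on $B(c,3r_k)$, and vanishes beyond distance $13r_k$ from $c$.

Every other earlier tent nearby belongs to the island or lies in the tent of an earlier move. This proves the qualitative assertions.

Each correction multiplies the local Lipschitz constant by at most $K$. So the correction at $(j,y)$ satisfies $|Dg|\le K^{b+1}r_j/r_k$, where $b$ counts the stages $j'\in(j,k)$ that have a move within $200r_{j'}$ of $y$. Its contribution to (5.3) is at most
$$
Kr_k^{-2}r_j^2\big(K^{4b}+T_{j,y}^4\big).
$$
If $b\ge1$, charge the first term to the nearby move of the largest such stage $j'$. Since $L$ is large, $K^{4b}\le r_{j'}$. At most $Kr_{j'}^3$ moves are charged to any one move. This gives (5.3). ∎

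Let $J_{k,c}$ be the indicator that the move $(k,c)$ is made and fails although its variable $t$ is soft.

**Lemma 5.4.** *For any $m$ distinct pairs $(k,c)$, we have $\mathbb E[\prod J_{k,c}\mid\mathcal D_0]\le\lambda^{2m}$.*

*Proof.* If $J_{k,c}=1$, then either $q$ is wide and the move fails, or $q$ is not wide and $t$ is soft. Fix one of these alternatives for each pair.

Given the information at a move and the vector $Y'$, the variable $t$ has law $q_{\mathcal T}$. It is independent of the outcome of the move and of all later moves. By Lemma 5.2, we may integrate out the events of the second kind, earliest first, gaining a factor $\theta$ for each.

The events of the first kind are adapted to the revealed information. Each has conditional probability at most $4\theta$, by Lemma 5.2 and (5.2). Summing over the alternatives gives $(5\theta)^m=\lambda^{2m}$. ∎

### 5.3. Live points die out

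We bound the event that a point is still live by a recursion over the scales. Quadratic growth enters when we bound the right side of (5.3).

For $k\ge1$, let $D_k(x)$ be the indicator that $\mathsf D(z,m)$ occurs for some $r_{k-1}<m\le r_k$ and $|z-x|\le2000r_k$. Define $D_0(x)$ in the same way, using all $m\le r_0$ and also the events $T_z^2\ge\kappa s^2$. Let $I_j(y)$ be the indicator that $V$ meets $B(y,2r_j)$.

For $x\in r_{k-1}\mathbb Z^3$, define $Z_k(x)$ by
$$
\begin{aligned}
Z_1(x)&=D_0(x)+\sum_{|z-x|\le2r_0}J_{0,z},\\
Z_{k+1}(x)&=D_k(x)+\sum_{y,y'}Z_k(y)Z_k(y')+\sum_{c,y}Z_k(y)\big(J_{k,c}+\mathcal E_k(c)\big),\\
\mathcal E_k(c)&=\frac K{\kappa s^2}\Big(T_{k,c}^4+r_k^{-2}\sum_{j=1}^{k-1}\sum_yr_j^6\,T_{j,y}^4\,I_j(y)\Big[D_j(y)+\sum_{|y'-y|\le r_j}Z_j(y')\Big]\Big).
\end{aligned}\tag{5.4}
$$
The ranges of summation are as follows.

- In the sum over $y,y'$, both points are within $1100r_k$ of $x$, and $|y-y'|\ge r_k/2$.
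- In the sum over $c,y$, we have $c\in r_k\mathbb Z^3$, $|c-x|\le25r_k$ and $|y-c|\le r_k$.
- In $\mathcal E_k(c)$, we have $y\in r_j\mathbb Z^3$ and $2r_k\le|y-c|\le14r_k$.

We consider only $k\le k_*+1$ and points within $n/2$ of the origin.

**Lemma 5.5.** *Let $p$ be live at the start of stage $k\ge1$, and suppose that no defect of radius greater than $r_{k-1}$ meets $B(p,r_k/100)$. Then $Z_k(x)\ge1$ at a nearest point $x$ to $p$.*

*Moreover, suppose that the move $(k,c)$ is made, its variable $t$ is not soft, and the central tent is at distance at least $r_k$ from the annulus in (5.3). Then $\mathcal E_k(c)\ge1$.*

*Proof.* For $k=1$, the first assertion follows from (5.1). Assume that it holds up to stage $k$.

Consider a move $(j,y)$ appearing in (5.3). Its island contains a point of $V$, since every defect and every stage-0 tent does. So $I_j(y)=1$. A defect of radius greater than $r_j$ is still live at stage $j$, so it cannot come within $1000r_j$ of this island. Hence either $D_j(y)=1$, or the induction hypothesis applies to a point of the island within $r_j/2$ of $y$. The second assertion now follows from (5.1) and (5.3).

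Next let $p$ satisfy the hypothesis at stage $k+1$. If $D_k(x)=0$, then no defect of radius greater than $r_{k-1}$ meets $B(p,1100r_k)$. There are two possibilities.

- The point $p$ lies in the tent of a failed move $(k,c)$. Then the last sum in $Z_{k+1}(x)$ is at least $1$.
- The point $p$ was live at stage $k$ but belonged to no island. Then two live points within $1002r_k$ of $p$ were more than $r_k$ apart, and the middle sum is at least $1$. ∎

**Lemma 5.6.** *We have $\mathbb EZ_k(x)\le\lambda^{k/2+1/4}$ and $\mathbb E\,\mathcal E_k(c)\le\lambda$.*

*Proof.* The variables $J$ are controlled given $\mathcal D_0$, whereas $D$ and $T$ are controlled by spatial conditioning. We first separate the two.

Expand (5.4) into monomials. Within a monomial, the variables $J$ have distinct indices, since they come from different stages or disjoint regions. By the inequality of arithmetic and geometric means,
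$$
\prod J\prod D_j\prod T^4\le\frac12\prod\frac J\lambda\prod\lambda^{j+1}+\frac12\prod\lambda\prod\frac{D_j}{\lambda^{j+1}}\prod T^8 .
$$
In each term, the first product runs over the factors $J$ of the monomial and the second over its factors $D_j$.

The indicators $I$ are $\mathcal D_0$-measurable. So in the first term, Lemma 5.4 lets us replace each $J/\lambda$ by $\lambda$ when taking expectations. It therefore suffices to bound the variables $Z^*$ and $\mathcal E^*$ defined by (5.4) after the substitutions
$$
J\to\lambda,\qquad D_j\to D_j^*=\lambda^{j+1}+\lambda^{-j-1}D_j,\qquad T^4\to T^8 .
$$

**Spatial conditioning.** Let $x^{(r)}$ be the position $\hat x$ computed using only the noise at heights greater than $r$. Then $|x^{(r)}-\hat x|\le s\log_2(2r)/R$. Let $\mathcal F(x,r)$ be generated by $u$ and $U$ outside $B(x,r)$, and by the spins outside $Q(x^{(r)},r)$.

Call a variable *local at $(y,r')$* if it depends only on $U$ in $B(y,r')$, on $u$ at the nodes of this tent and their ancestors, and on the spins in $Q(y^{(r')},r')$. By (4.1), such a variable is $\mathcal F(x,r)$-measurable when $|x-y|\ge3(r+r')$. Also $\mathcal F(x,r)\subset\mathcal F(y,r')$ when $B(y,r')\subset B(x,r/2)$.

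The indicator $I_j(y)$ is not local, so we enlarge it. Take $r=Kr_j$, large enough that $D_j(y)$, $T_{j,y}$ and the relevant $Z^*_j(y')$ are local at $(y,r/2)$. In $\mathcal E_k^*$, replace $I_j(y)$ by the indicator $A_{j,k}(y)$ that the surface crosses the region between $Q(y^{(r)},2r)$ and the complement of $Q(y^{(r)},r_k/10)$.

Every component of the interface reaches the boundary of $\Lambda$, so $A_{j,k}(y)\ge I_j(y)$. Whether a contour is long can be decided within one cell, so $A_{j,k}(y)$ is $\mathcal F(y,r)$-measurable. With this replacement, $Z^*_k(x)$ is local at $(x,r_k/100)$, by induction.

**The recursion.** Let $a_k$ be the essential supremum of $\mathbb E[Z_k^*(x)\mid\mathcal F(x,r_k/100)]$, taken also over $x$. If $\delta$ is small, then (4.4) and $\mathbb ET_v^8\le K$ show that $D_k$ has conditional expectation at most $\lambda^{2k+2}$, for every $k$. So $D_k^*$ has conditional expectation at most $2\lambda^{k+1}$.

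In each term of $\mathcal E_k^*(c)$, condition on $\mathcal F(y,r)$. The nodes defining $T_{j,y}$ lie above the tents in which the $Z^*_j(y')$ are local, and (4.4) holds given $u$. Hence
$$
\mathbb E\Big[T_{j,y}^8\Big(D_j^*(y)+\sum_{y'}Z_j^*(y')\Big)\Bigm|\mathcal F(y,r)\Big]\le K(\lambda^{j+1}+a_j).
$$
Here and below, $K$ may depend on $L$ but not on $\lambda$.

By Lemma 2.3(b), the conditional expectation of $\sum_yA_{j,k}(y)$ is at most $Cr_k^2/\delta$. Therefore
$$
\mathbb E[\mathcal E_k^*(c)\mid\mathcal F(x,r_{k+1}/100)]\le\frac C{\kappa s^2\delta}\Big(1+\sum_{j<k}r_j^6(\lambda^{j+1}+a_j)\Big).\tag{5.5}
$$

Choose $\lambda$ with $L^6\sqrt\lambda\le\frac12$, and assume $a_j\le\lambda^{j/2+1/4}$ for $j\le k$. The sum in (5.5) is then bounded. Since $s^2\delta=\delta^{-1/2}$, the right side is at most $\lambda$ for small $\delta$.

In (5.4), both $Z_k^*(y')$ and $\mathcal E_k^*(c)$ are $\mathcal F(y,r_k/100)$-measurable. Thus
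$$
a_1\le K\lambda,\qquad a_{k+1}\le2\lambda^{k+1}+Ka_k^2+K\lambda a_k .
$$
For small $\lambda$, this closes the induction. ∎

*Proof of Proposition 5.1.* Let $k=k_*+1$. By (4.4) and Lemmas 5.5 and 5.6, with probability tending to $1$ as $n\to\infty$, no point $p$ with $r_k/4\le|p|\le1001r_k$ is live at the start of stage $k$. The central tent then belongs to an island, and the move $(k,0)$ is made.

Its variable $t$ fails to be soft with probability at most $\lambda$, by the same lemmas. By Lemma 5.2, its density $q$ is therefore wide except with probability $\lambda+\theta+o(1)$.

No earlier move changed $Y$ on the central tent, so $X=Y'+t$ there. Given the revealed information and $Y'$, increasing $t$ by $2$ translates $\zeta$ by $2e_1$ on the support of $f$. Indeed, that support lies well inside the region governed by the central tent, because $|W|\le s\log_2(4n)$.

By Lemma 5.2,
$$
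|\mathbb Ef(\zeta)-\mathbb Ef(S\zeta)|\le2(3\theta+\lambda+\theta)+o(1),
$$
uniformly in $\eta$. ∎

## 6. Identification of the periodic states

Let $\nu$ be an extremal Gibbs state. By Theorem 1.4 and tail triviality, it is invariant and ergodic under $\Gamma=(2\mathbb Z)^2\times\{0\}$. The same holds for a product of two such states. We first find the phases of $\nu$ far above and far below. We then determine $\nu$ by reflecting it in the layers.

### 6.1. The phases at vertical infinity

**Lemma 6.1.** *As $i\to+\infty$, the state $\nu$ seen from layer $i$ converges to $\mu^+$ or to $\mu^-$. The same holds as $i\to-\infty$.*

*Proof.* Let $\zeta$ be obtained from $\xi$ by deleting the bounded components of its surface. By Proposition 2.2(c), each site is enclosed by finitely many of them. So $\zeta$ is well defined, and it is the limit of the interfaces in growing boxes.

By Lemma 2.3(b), the expected number of bonds in $Q(0,r)$ on which $\zeta$ changes sign is $O(r^2)$. By periodicity, each vertical column meets finitely many such bonds. Hence $\zeta$ has a limit at the top of each column, and this limit is the same for all columns. It is deterministic by ergodicity.

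Now apply Proposition 2.2(b). Applied with constant boundary conditions, it also shows that $f_\alpha(\pm)$ is within $\alpha$ of $\mu^\pm(f)$. ∎

### 6.2. Infinite clusters have one sign

Let $\bar\sigma$ be the reflection of $\sigma$ in a layer. We consider the following fields with values in $\{-1,0,1\}$:

1. $\sigma$, if both limits of $\nu$ are $\mu^+$;
2. $\mathsf s=(\sigma+\bar\sigma)/2$ and $\mathsf t=(\sigma-\bar\sigma)/2$ on the upper half-space, if the limits of $\nu$ are $\mu^+$ above and $\mu^-$ below;
3. $(\sigma-\sigma')/2$, for independent samples of two extremal states with the limits in case 2.

Given its support, each field is a zero-field Ising ferromagnet with bounded couplings $J_e$. Open each bond between equal nonzero values with probability $p_e=1-e^{-2J_e}$, and call the open components *clusters*. Given the bonds, the finite clusters have independent fair signs.

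If all infinite clusters have the same sign, then a bond within the support is open with conditional probability at least $\tanh J_e$, given the other bonds. In particular, suppose that all infinite clusters of $\sigma$ are plus. Its minus sites are then covered by the finite clusters of independent planar percolations with parameter $\tanh\beta$. A long path of such sites requires a chain of distinct closed dual components with neighbouring interiors. A Peierls sum gives:
$$
\text{connected sets of minus sites have diameters with exponential tails.}\tag{6.1}
$$
This applies in particular to $\mu^+$.

**Lemma 6.2.** *In each of the three cases, there are almost surely no two infinite clusters of opposite signs.*

*Proof.* Suppose otherwise. By finite energy and ergodicity, there is a bond $e$ whose $\Gamma$-translates join infinite clusters of opposite signs with density $\alpha>0$. Choose $r'$ so that, with probability at least $1-p_e\alpha/5$, neither end of $e$ lies in a finite cluster of diameter at least $r'$.

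We use a statistic in the style of [2]. Consider the translates $e'$ of $e$ above $[-n,n]^2$ whose ends have the same sign and are both joined to distance $r'$ by open paths avoiding $e'$. Let $N$ be the sum of $p_e-\mathbf 1\{e'\text{ open}\}$ over them. Given the spins, the summands are bounded, centred and finitely dependent. So under any boundary condition,
$$
\mathbb P(|N|\ge p_e\alpha n^2/5)\le 2e^{-c'n^2},\tag{6.2}
$$
where $c'>0$ depends only on $r'$, $\alpha$ and $p_e$.

Condition on the support of the field, and on its values outside $[-n,n]^2\times[-H,H]$. Explore, for $r$ steps, the connected sets of negative sites attached to the top and bottom of this box. A negative site requires a minority spin of one of the underlying samples. Choose $r$, then $H$, then $n$ large. By Lemma 6.1 and (6.1), the unexplored region has at most $\alpha'n^2$ negative boundary sites with probability at least $\frac12$, where $\alpha'$ is as small as we like.

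Flip these boundary sites and all clusters attached to them. The result has the law under the plus boundary condition, conditioned on there being no open path from the flipped boundary sites to the other boundary sites. This event has probability at least $e^{-C\alpha'n^2}$. For small $\alpha'$, (6.2) shows that $|N|<p_e\alpha n^2/5$ both before and after the flip, with probability tending to $1$.

However, each bond between infinite clusters of opposite signs adds $p_e$ to $N$ when we flip. A term of $N$ can decrease only if its bond touches a finite cluster of diameter at least $r'$. So $N$ increases by at least $(\frac45-o(1))p_e\alpha n^2$, a contradiction. ∎

### 6.3. Comparison with the Dobrushin boundary condition

The next lemma is a variant of the inequalities used in [3, 20]. Consider fields $\mathsf s,\mathsf t$ on a finite set, with supports $A$ and $A^c$. Suppose that
$$
\mathbb P(A)\propto Z_{\mathsf s}(A)\,Z_{\mathsf t}(A^c)\prod_{v\in A}b_v,\tag{6.3}
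$$
where the $b_v$ are arbitrary positive weights, and some sites may be forced to lie in $A$. Given $A$, the two fields are independent ferromagnets with nonnegative external fields and partition functions $Z_{\mathsf s}(A)$ and $Z_{\mathsf t}(A^c)$.

**Lemma 6.3.** *Conditioning on $\mathsf t=+1$ at a set of sites decreases every $\mathbb E\mathsf s_v$ and increases every $\mathbb E\mathsf t_v$.*

*Proof.* By Griffiths' inequalities, both partition functions are log-supermodular in $A$. So (6.3) satisfies the FKG lattice condition. Given $A$, the conditioning event has a probability that decreases in $A$, again by Griffiths' inequalities. Hence the conditioning makes $A$ stochastically smaller.

Finally, $\mathbb E[\mathsf s_v\mid A]$ increases in $A$, while $\mathbb E[\mathsf t_v\mid A]$ decreases in $A$ and increases under the conditioning. ∎

Reflect in the plane $i=-\frac12$. The Dobrushin boundary condition at height $0$ becomes $\mathsf t=+1$. By Lemma 6.3, its magnetization in layer $i$ converges to a number $m_i$ along any exhausting sequence of symmetric domains, including infinite vertical cylinders. We have $m_i=-m_{-1-i}\ge0$ for $i\ge0$. By van Beijeren's inequality [3], $m_0$ is at least the planar spontaneous magnetization, so $m_0\ge0.9$.

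*Proof of Theorem 1.1.* Suppose first that both limits of $\nu$ are $\mu^+$. By Lemma 6.2, the infinite clusters have one sign. It is plus, because the magnetization is positive far above. By (6.1), every finite set is surrounded by plus spins, so $\nu=\mu^+$. If both limits are $\mu^-$, then $\nu=\mu^-$.

Up to the spin flip, it remains to treat a state $\nu$ with limits $\mu^+$ above and $\mu^-$ below.

**The signs of the layers.** Reflect in layer $k$. The infinite clusters of $\mathsf t$ are positive, and those of $\mathsf s$ have a deterministic sign $\chi_k$. Layer $k$ lies in the support of $\mathsf s$, and its open bonds dominate percolation with parameter $\tanh\beta$. So $\chi_k\nu(\sigma_v)\ge0.9$ on layer $k$.

There is therefore a $k$ with $\chi_k=+$ and $\chi_{k-1}=-$. Translate so that $k=0$.

**The magnetization.** Reflect in layer $0$. Fix a finite set, a large planar annulus around its projection, and a large height $H$. Reveal the fields outside a much larger box, and then all negative clusters of $\mathsf s$ and $\mathsf t$ attached to the outside. These clusters are finite. So with probability close to $1$, they avoid the cylinder of height $H$ over the annulus and its interior.

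With probability close to $1$, the annulus in layer $0$ contains an open circuit, and the outermost one is positive. Reveal this circuit from the outside, together with its sign.

The conditional law has the form (6.3). Indeed, a closed bond to a revealed cluster contributes only to $b_v$, and a revealed bond in layer $0$ has its coupling replaced by $0$ or $\infty$.

Now condition also on $\mathsf t=+1$ on the sides and top of the cylinder over the circuit. Inside the cylinder, this gives the Dobrushin boundary condition. Apply Lemma 6.3, and let the outer box, then $H$, then the annulus grow. Along any column, the differences $d_i=\nu(\sigma_{(x,y,i)})-m_i$ satisfy
$$
d_j+d_{-j}\ge0,\qquad d_j\le d_{-j}\qquad(j\ge0).
$$
Reflecting in layer $-1$ and exchanging the signs gives
$$
d_{j-1}+d_{-j-1}\le0,\qquad d_{j-1}\le d_{-j-1}\qquad(j\ge0).
$$
Thus $d_i\ge0$ for $i\le0$, and $d_i\le0$ for $i\ge-1$. So $d_0=d_{-1}=0$. Using the two inequalities for sums alternately gives $d_i=0$ for all $i$.

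**Uniqueness.** Let $\nu,\nu'$ be two such states with $k=0$. They have the same magnetizations. By Lemma 6.2, the infinite clusters of $(\sigma-\sigma')/2$ have one deterministic sign, so there are none. The pair $(\sigma,\sigma')$ is then exchangeable, and $\nu=\nu'$.

**Existence.** We have shown that every extremal state other than $\mu^+$ and $\mu^-$ is a vertical translate of a single state $\nu_0$, or of its spin flip. If $\nu_0$ exists, then the expectation of $\sigma_{(0,0,0)}-\sigma_{(0,0,-1)}$ under it is $2m_0\ge1.8$. Under every other extremal state this expectation is at most $0.1$.

Under any limit point of the Dobrushin boundary condition at height $0$, the expectation equals $2m_0$. By the extremal decomposition, $\nu_0$ exists and every such limit point equals it. Thus $\nu_0=\mu_0^\pm$. ∎

## Appendix A. The cluster expansion

We prove Proposition 2.2. We use the standard tree bound: if objects with weights $\omega\ge0$ satisfy $\sum_{o'\sim o}\omega(o')e^{a(o')}\le a(o)$ for all $o$, then the connected sets containing $o$ have total weight at most $\omega(o)e^{a(o)}$.

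**Linked families.** For a linked family, $e^{-\varepsilon\operatorname{area}}$ is at most $e^{\operatorname{len}}$ times the product of $e^{-\varepsilon d}$ over the lengths $d$ of the segments of its tree. A contour $\gamma$ has at most $2|\gamma|$ crossings, and $\sum_{d\in\mathbb Z}e^{-\varepsilon|d|}\le3/\varepsilon$. The long inner contours through a given crossing satisfy $\sum e^{-(\beta-2)|\gamma|}\le e^{-2R}$. The tree bound with $a(\gamma)=|\gamma|$ proves the second estimate in (c).

**Clouds.** Fix $\zeta$. A configuration with this interface is specified by its bubbles and its short contours. For a vertical bond $b$, let $N_b$ be the number of short contours enclosing one of its ends. Up to a constant, the Boltzmann factor of $b$ is
$$
e^{-2\varepsilon\mathbf 1\{b\text{ is a ceiling bond of }\xi\}}\big(1+(e^{\pm2\varepsilon}-1)\mathbf 1\{N_b\text{ odd}\}\big),
$$
with the plus sign for ceiling bonds. Expand the product of the brackets, and call the chosen bonds *used*.

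Attach each used bond to all short contours enclosing one of its ends. Call the connected sets of short contours and used bonds *clouds*. Let $\|P\|$ be the length of a cloud $P$ plus its number of bonds. Its weight satisfies $|\omega(P)|\le e^{-2\beta\operatorname{len}}(3\varepsilon)^{\#\text{bonds}}$.

A short contour $\gamma$ can be attached to at most $2|\gamma|^2$ bonds, and $\varepsilon|\gamma|\le\delta$. Every used bond is attached to at least one contour. The tree bound gives
$$
\sum_{P\text{ enclosing a given site}}|\omega(P)|e^{3\|P\|}\le e^{-\beta},\qquad\sum_{P\text{ using a given bond}}|\omega(P)|e^{3\|P\|}\le\varepsilon e^{-\beta}.\tag{A.1}
$$

**Polymers.** Give a bubble the weight $e^{-2\beta\operatorname{len}-2\varepsilon\operatorname{area}}$ and the size $\|\cdot\|=\operatorname{len}+\frac\varepsilon3\operatorname{area}$. Say that two objects, each a cloud or a bubble, *touch* if one of the following holds:

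- their contours are incompatible;
- they are bubbles whose traces meet;
- a used bond of one is enclosed by a short contour of the other, or is a ceiling bond of the other, a bubble.

By (A.1) and the estimate for linked families,
$$
\sum_{o'\text{ touching }o}|\omega(o')|e^{3\|o'\|}\le\|o\| .\tag{A.2}
$$

Join a cloud to a bubble if it uses a ceiling bond of that bubble, and call the resulting connected sets *polymers*. Their weights multiply, and the only constraint between distinct polymers is that they do not touch. The weight of a polymer depends on $\zeta$ locally, through compatibility with $\zeta$ and through the signs of its used bonds.

By (A.2) and the tree bound, the polymer weights multiplied by $e^{\|\cdot\|}$ satisfy the Kotecký–Preiss criterion [17] with $a=\|\cdot\|$. By [10, Theorem 5.4], the logarithm of the partition function is a sum $\sum_{\mathcal X}\Phi_\zeta(\mathcal X)$ over clusters of polymers, and
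$$
\sum_{\mathcal X\ni P}|\Phi_\zeta(\mathcal X)|e^{\|\mathcal X\|}\le|\omega(P)|e^{2\|P\|}.\tag{A.3}
$$
A cluster has diameter at most $K\|\mathcal X\|$.

**Proof of (a).** A cluster without used bonds or bubbles lies in one layer. Its weight is a constant times the indicator that $\zeta$ avoids the set $\Delta$ of edges incompatible with it. These clusters give $\varphi(\Delta)$ when $\operatorname{diam}\Delta\le\ell^{1/5}$.

Assign every other cluster to a site at one of its used bonds or bubble contours, or to any of its sites if it has neither. Group these clusters by their range $d$, and include the term $-2\varepsilon\operatorname{area}(\zeta)$. This defines $h_{v,d}$. The bound $C\varepsilon e^{-cd}$ follows from (A.1) and (A.3), since $e^{-R}$ and $e^{-c\ell^{1/5}}$ are both smaller than $\varepsilon$.

**Proof of (b).** It suffices to treat $f=\prod_{v\in A}\sigma_v$. Inserting $f$ produces the factor $\prod_{v\in A}\zeta_v$ and changes the signs of some polymers enclosing sites of $A$. The ratio of partition functions is the exponential of a sum over clusters containing such polymers. Truncating this sum by means of (A.3) gives $f_\alpha$.

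**Proof of the first estimate in (c).** Expand the clouds alone, with $\xi$ as the background. Deleting a removable family $\mathcal C$ multiplies the bare weight of $\xi$ by at least
$$
\exp\big(2\beta\operatorname{len}(\mathcal C)+2\varepsilon\operatorname{area}(\mathcal C)-4\varepsilon\sqrt R\operatorname{len}(\mathcal C)\big).
$$
It changes only those clusters that are incompatible with $\mathcal C$ or use one of its ceiling bonds. By (A.1) and (A.3), their total contribution is at most $Ke^{-\beta}(\operatorname{len}(\mathcal C)+\varepsilon\operatorname{area}(\mathcal C))$. The deletion is injective, and the estimate follows. ∎
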